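\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\les}{\lesssim}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\lr}{V^{\mathrm{lr}}}
\newcommand{\sr}{V^{\mathrm{sr}}}

\title[Limiting absorption for potentials with integrable gradient]
{A SHARP LIMITING ABSORPTION PRINCIPLE FOR LONG RANGE POTENTIALS WITH INTEGRABLE GRADIENT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Limiting absorption principle; singular continuous spectrum; long range potentials; commutators; amalgam spaces}
\subjclass[2020]{35P25, 35J10, 47A10, 42B37}

\begin{document}

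\begin{abstract}
We prove that $H=-\Delta+V$ on $\R^d$, $d\ge2$, has no singular continuous spectrum if $V$ decays and
\[
 \nabla V\in L^{q,1}(\R^d),\qquad q=\frac{d+2}{3}.
\]
For $d=1$ this is Weidmann's condition $V'\in L^1$. We need no smallness, sign or weighted condition. The positive eigenvalues are discrete and bounded by $C\|\nabla V\|_{q,1}^q$, and away from them the resolvent satisfies a uniform estimate with values in weak $L^{2(d+2)/(d-1)}$.

We also show that $q$ is the critical exponent in every dimension: both the resolvent estimate and the eigenvalue bound fail under the assumption $\nabla V\in L^s$, for each $s>q$.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Weidmann \cite{W} states that the spectrum of $-d^2/dx^2+V$ is purely absolutely continuous in $(0,\infty)$ as soon as
\begin{equation}\label{weid}
 V=\lr+\sr,\qquad (\lr)'\in L^1,\quad \sr\in L^1,\quad \lr(x)\to0\ \text{ as } |x|\to\infty .
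\end{equation}
This condition admits long range potentials and is translation invariant. The problem we consider is to find its counterpart for $H=-\Delta+V$ on $\R^d$, $d\ge2$. For which exponents $s$ does $\nabla V\in L^s(\R^d)$ imply a limiting absorption principle, and hence the absence of singular continuous spectrum?

The standard long range theory of Ikebe--Sait\=o \cite{IkS}, Lavine \cite{L} and Mourre \cite{Mo} works with conditions such as $|\nabla V|\les\bra{x}^{-1-\epsilon}$; see \cite{JM,La,Ma} for refinements. It measures decay from a fixed origin, and does not apply, for instance, to an infinite sum of small long range bumps in arbitrary positions.

Translation invariant conditions were studied by Goldberg--Schlag \cite{GS} and Ionescu--Schlag \cite{IS}, by means of the uniform Sobolev estimates of \cite{KRS}. They cover $V\in L^{(d+1)/2}$, a class in which positive eigenvalues are absent \cite{KT2} and beyond which they can occur \cite{IJ,FS}. This is a short range theory, in which $V$ is treated as a perturbation in the free resolvent estimate. Combined with the Sobolev embedding, it answers the question for Lipschitz potentials when
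\[
 1\le s\le\frac{d(d+1)}{3d+1}.
\]
This range is empty for $d=2$ and ends at $6/5$ for $d=3$. We know of no earlier result beyond it.

Here we determine the critical exponent in all dimensions. Throughout the paper
\begin{equation}\label{exps}
 q=\frac{d+2}{3},\qquad p=\frac{2(d+2)}{d-1},\qquad q^*=\frac{dq}{d-q},
 \qquad\text{so that}\quad \frac1q+\frac2p=1 .
\end{equation}
We write $\|\cdot\|_{s,1}$ and $\|\cdot\|_{s,\infty}$ for the Lorentz norms, and $\|f\|_Y=\|f\|_{p',1}+\|f\|_2$.

\medskip
\noindent\textbf{Assumption (V):}\ \ $V=\lr+\sr$ with real valued $\lr,\sr$ such that
\[
 \nabla\lr\in L^{q,1},\qquad \lr\in L^{q^*},\qquad \sr\in L^{q,1}\cap L^r
\]
for some finite $r$ with $r\ge2$ and $r>d/2$.

\begin{rem}
By the Sobolev inequality, the condition $\lr\in L^{q^*}$ only fixes an additive constant. Thus \textbf{(V)} holds for every Lipschitz potential which tends to zero and has $\nabla V\in L^s$ for some $1\le s<q$. Since $\max\{2,d/2\}<q^*\le d+2$, the potential is $\Delta$--compact. Hence $H$ is self--adjoint on $H^2(\R^d)$, with core $C_c^\infty$ and essential spectrum $[0,\infty)$.
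\end{rem}

Our main result is the following.

\begin{thm}\label{main}
Let $d\ge2$ and assume \textbf{(V)}.
\begin{enumerate}
\item[(i)] Each compact subset of $(0,\infty)$ contains at most finitely many eigenvalues of $H$, counted with multiplicity.
\item[(ii)] If $\Sigma\subset(0,\infty)$ is compact and contains no eigenvalue, then
\begin{equation}\label{LAP}
 \sup_{\lambda\in\Sigma,\ 0<|\epsilon|\le1}\|(H-\lambda-i\epsilon)^{-1}f\|_{p,\infty}\le C_{\Sigma,V}\|f\|_Y .
\end{equation}
\item[(iii)] $\sigma_{\rm sc}(H)=\emptyset$ and $\sigma_{\rm ac}(H)=[0,\infty)$.
\end{enumerate}
\end{thm}

In the absence of a short range part, the eigenvalues satisfy a scale invariant bound.

\begin{thm}\label{high}
Assume \textbf{(V)} with $\sr=0$. Then every positive eigenvalue $\lambda$ of $H$ satisfies
\[
 \lambda\le C_d\|\nabla V\|_{q,1}^q .
\]
In particular the spectrum is purely absolutely continuous above this value.
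\end{thm}

Neither theorem holds with a larger exponent in place of $q$.

\begin{thm}\label{sharp}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] There are smooth real potentials $V_M$, $M\ge1$, such that $1$ is an eigenvalue of $-\Delta+V_M$, while for every $q<s\le\infty$
\[
 \|V_M\|_{q^*}+\|V_M\|_\infty+\|\nabla V_M\|_s\to0\qquad\text{as } M\to\infty .
\]
\item[(ii)] There is a real $V\in L^{q^*}\cap L^\infty$, with $\nabla V\in L^s$ for all $s>q$, such that \eqref{LAP} fails on every nondegenerate compact interval $\Sigma\subset(0,\infty)$.
\end{enumerate}
\end{thm}

\begin{rem}
Heuristically, $q$ is the threshold for trapping. A channel of width $\ell$, depth $\ell^{-2}$ and length $L$ guides waves of unit frequency, and can turn them through an angle $L\ell^{-3}$. It contributes $L\ell^{d-1-3s}$ to $\int|\nabla V|^s$, and the two quantities agree when $s=q$. Such channels are allowed by \textbf{(V)}. Because of them, $p$ cannot be lowered in \eqref{LAP}, and in particular the Stein--Tomas exponent $2(d+1)/(d-1)$ is not available; see Subsection \ref{guides}.
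\end{rem}

\begin{rem}
We do not decide whether $L^{q,1}$ can be replaced by $L^q$, whether positive eigenvalues actually occur under \textbf{(V)}, or whether singular continuous spectrum appears for every $s>q$. Our class of potentials complements those of \cite{L} and \cite{IS}, and does not contain them.
\end{rem}

In the proof we regard one coordinate as time, and cut $\R^d$ into $O(1/\delta)$ slabs in which the force can change the momentum only by $O(\delta)$. On each slab we remove the frequencies of $V$ above $\delta$, and show that the resulting propagator has kernel $O(|t|^{-(d-1)/2}+\delta^{d-1})$. To do so we estimate iterated commutators of the propagator and work in amalgam spaces. This technique is due to Jensen--Nakamura \cite{JN}, and we use it with a variable scale as in D'Ancona--Nicola \cite{DN} and Bui--D'Ancona--Nicola \cite{BDN}. In those papers the commutators of the generator are controlled in operator norm. Here they are controlled only after integration in time, by the very estimate that we wish to prove, and we close the argument by induction on the length of the time interval.

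The exponent $p$ is familiar from spectral cluster estimates for Lipschitz metrics \cite{SS,KST}. The idea of adapting the length of the slabs to the level of concentration appears there, in the work of Koch--Smith--Tataru \cite{KST}. Our passage to large potentials uses truncated weights in several directions, as in \cite[Section 3]{IS}. The potentials $V_M$ modify the example of Ionescu--Jerison \cite{IJ}, in the form given by Frank--Simon \cite{FS}.

Section \ref{proofs} contains all the proofs. In Section \ref{appl} we apply Theorem \ref{main} to Coulomb potentials of arbitrary finite charge distributions, to anisotropic potentials, and to infinite families of waveguides.

\section{Proof of the theorems}\label{proofs}

Let $n=d-1$, so that $q=(n+3)/3$ and $p=2(n+3)/n$. We write $x=(t,y)\in\R\times\R^n$, with dual variables $(\tau,\xi)$, and $D_t=-i\partial_t$, $D=-i\nabla_y$. We normalize
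\[
 \|f\|_{s,1}=\int_0^\infty|\{|f|>z\}|^{1/s}\,dz,\qquad
 \|f\|_{s,\infty}=\sup_{z>0}z\,|\{|f|>z\}|^{1/s}.
\]
For $1<s<\infty$ the first is a norm and the second is equivalent to one. H\"older's inequality gives
\begin{equation}\label{holder}
 \|fg\|_1\les\|f\|_{p',1}\|g\|_{p,\infty},\qquad
 \|fg\|_{p',1}\les\|f\|_{q,1}\|g\|_{p,\infty}.
\end{equation}
If $E$ is the disjoint union of sets $E_i$, the definitions and Minkowski's inequality give
\begin{equation}\label{disj}
 \sum_i\|1_{E_i}f\|_{s,1}^s\le\|1_Ef\|_{s,1}^s,\qquad
 \|1_Ef\|_{s,\infty}^s\le\sum_i\|1_{E_i}f\|_{s,\infty}^s .
\end{equation}
For $I\subset\R$, we abbreviate $L^{s,1}(I\times\R^n)$ to $L^{s,1}(I)$, and similarly for the other spaces.

\subsection{Amalgam spaces}

For $0<\kappa\le1$ let $\phi_\kappa(y)=c_n\kappa^n\bra{\kappa y}^{-n-1}$, with $\int\phi_\kappa=1$. For $g=g(y)$, $v=v(t,y)$ and a compact interval $I$, we define
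\[
 \A_\kappa g=(\phi_\kappa*|g|^2)^{1/2},\qquad
 \|v\|_{X_\kappa(I)}=\kappa^{-1/p}\|\A_\kappa v\|_{L^{p,\infty}(I)},
\]
where the convolution is in $y$. We have
\begin{equation}\label{triv}
 \|\A_\kappa g\|_2=\|g\|_2,\qquad \|\A_\kappa g\|_\infty\les\kappa^{n/2}\|g\|_2,\qquad
 \|\A_\kappa g\|_p\les\kappa^{3/p}\|g\|_2 .
\end{equation}
Fix a real radial $\chi\in C_c^\infty(\R^n)$ with $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$, and put $P_\kappa=\chi(D/\kappa)$. For bounded Lipschitz functions $b$,
\begin{align}
 |(P_\kappa-P_{\kappa/2})b|&\les\kappa^{-1}\phi_\kappa*|\nabla b|,\label{LP1}\\
 |D^\beta b|&\les_\beta\kappa^{|\beta|-1}\phi_\kappa*|\nabla b|
 \qquad\text{if }\beta\ne0,\ \operatorname{supp}\widehat b\subset\{|\xi|\le2\kappa\}.\label{LP2}
\end{align}
Indeed, in both cases the function on the left is the convolution of $\nabla b$ with a rescaled Schwartz function.

Given $c(y)$ and $\sigma(\zeta,\xi)$, let $Q[c,\sigma]$ be the operator
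\[
 Q[c,\sigma]g(y)=(2\pi)^{-2n}\iint e^{iy\cdot(\xi+\zeta)}\sigma(\zeta,\xi)\,\widehat c(\zeta)\,\widehat g(\xi)\,d\zeta\,d\xi .
\]
If $\sigma=m(\xi)$, this is $c\,m(D)$.

\begin{lem}\label{symbol}
Let $c$ be bounded, with $\widehat c$ supported in the unit ball and $|c|\le\phi_\kappa*W$ for some $W\ge0$. Let $\sigma$ be smooth and supported in $\{|\xi|\le1\}$. Then, for some $k=k(n)$,
\[
 |\bra{Q[c,\sigma]g,\varphi}|\les\|\sigma\|_{C^k}\int W\,\A_\kappa g\,\A_\kappa\varphi\,dy .
\]
\end{lem}

\begin{proof}
Writing $\chi(\zeta)\sigma(\zeta,\xi)$ as a Fourier integral, we get
\[
 Q[c,\sigma]g(y)=\iint F(z,z')\,c(y+z)\,g(y+z')\,dz\,dz',
\]
where $\iint\bra z^{n+1}\bra{z'}^{n+1}|F|\les\|\sigma\|_{C^k}$. Since $\kappa\le1$, we have $\phi_\kappa(y+z)\les\bra z^{n+1}\phi_\kappa(y)$. So the translations cost at most the factor $\bra z^{n+1}\bra{z'}^{n+1}$. It remains to note that
\[
 \int(\phi_\kappa*W)|g\varphi|=\int W\,(\phi_\kappa*|g\varphi|)\le\int W\,\A_\kappa g\,\A_\kappa\varphi .\qedhere
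\]
\end{proof}

Given $W(t,y)\ge0$, we say that a continuous family $Q(t)$ of bounded operators is \emph{of type $\kappa$} if
\[
 |\bra{Q(t)g,\varphi}|\les\kappa^{-1}\int W(t,y)\,\A_\kappa g\,\A_\kappa\varphi\,dy .
\]
This property is preserved by taking adjoints. For continuous $h:I\to L^2(\R^n)$ we set
\[
 \|h\|_\V=\sup_t\|h(t)\|_2+\sup_{t_0<t_1<\cdots}\Big(\sum_i\|h(t_{i+1})-h(t_i)\|_2^{p'}\Big)^{1/p'} .
\]
Part (i) of the next lemma is the embedding $V^{p'}\subset U^2$ of \cite{KT1,HHK}. We include its short proof.

\begin{lem}\label{transfer}
Let $U(t)$, $t\in I$, be a strongly continuous family of unitary operators on $L^2(\R^n)$. Let $\mathcal X$ be either $X_\kappa(I)$ or $L^2(I\times\R^n,w\,dx)$ with $0\le w\le1$. Assume $\|U(t)f\|_{\mathcal X}\le K\|f\|_2$ for all $f$.
\begin{enumerate}
\item[(i)] We have $\|U(t)h(t)\|_{\mathcal X}\les K\|h\|_\V$.
\item[(ii)] Let $\mathcal X=X_\kappa(I)$ and $s\in I$. If $g\in L^1(I;L^2)$ satisfies $|\bra{g(t),\varphi}|\le\int G(t,y)\A_\kappa\varphi\,dy$ for all $\varphi\in L^2$, then
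\[
 \Big\|\int_s^tU(t')^*g(t')\,dt'\Big\|_\V\les K\kappa^{1/p}\|G\|_{L^{p',1}(I)} .
\]
In particular, if $Q$ is of type $\kappa$ and $v\in C(I;L^2)$, then
\begin{equation}\label{duh}
 \Big\|\int_s^tU(t')^*Q(t')v(t')\,dt'\Big\|_\V\les K\kappa^{-1/q}\|W\|_{L^{q,1}(I)}\|v\|_{X_\kappa(I)} .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\|h\|_\V=1$. For $i\ge0$, cut $I$ each time $h$ has moved by $2^{-i}$ from its value at the previous cut. This gives a step function $h_i$ with at most $1+2^{ip'}$ steps and $\sup_t\|h-h_i\|_2\le2^{-i}$. Put $h_{-1}=0$. Then $h_i-h_{i-1}$ has $O(2^{ip'})$ steps and values of norm $O(2^{-i})$. The square of the $\mathcal X$ norm is subadditive over disjoint time intervals, by \eqref{disj} and $p>2$. Hence
\[
 \|U(t)(h_i-h_{i-1})\|_{\mathcal X}\les K2^{i(p'/2-1)},
\]
which is summable because $p'<2$.

(ii) Pairing with $f\in L^2$ and using \eqref{holder}, we find that the integral of $U^*g$ over an interval $J\subset I$ has norm $\les K\kappa^{1/p}\|G\|_{L^{p',1}(J)}$. The first claim follows from \eqref{disj}. For \eqref{duh} we take $G=C\kappa^{-1}W\A_\kappa v$ and use \eqref{holder} and \eqref{exps}.
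\end{proof}

\subsection{Commutator estimates}

We now study the equation
\begin{equation}\label{evol}
 (D_t+a(D)+B(t))v=0,\qquad B(t)=\sum_{j\ge1}\big(b_j(t,\cdot)\,m_j(D)+m_j(D)\,b_j(t,\cdot)\big).
\end{equation}

\medskip
\noindent\textbf{Assumption (B):}\ \ The function $a$ is real and smooth on $\R^n$, its Hessian is bounded below by the identity, and each of its derivatives of order at least two is bounded. The $m_j$ are real, supported in the unit ball, and $\sum_j\|m_j\|_{C^k}<\infty$ for all $k$. The $b_j$ are real, uniformly bounded and uniformly Lipschitz on $\R^d$, and their Fourier transforms in $y$ are supported in the unit ball.
\medskip

We regard $a$ and $(m_j)$ as fixed, and constants may depend on them, but not on $b=(b_j)$. The operator $B(t)$ is bounded, self--adjoint and norm continuous, so \eqref{evol} has a unitary propagator $U(t,s)$. We measure $b$ by
\[
 W=\sup_j|\nabla_yb_j|,\qquad Z=\sup_j|b_j|,\qquad
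 N_b(I)=\|W\|_{L^{q,1}(I)}^q+\|Z\|_{L^{d+2}(I)}^{d+2}.
\]
By \eqref{disj}, $N_b$ is superadditive. When finite, it depends continuously on the endpoints. Therefore an interval with $N_b\le k\rho$, $k\in\mathbb N$, splits into at most $k$ intervals with $N_b\le\rho$. Moreover there is an integer $K_0=K_0(d)\ge1$ with
\begin{equation}\label{K0}
 N_{P_\delta b}(I)\le K_0N_b(I)\qquad\text{for all }\delta>0 .
\end{equation}

\begin{thm}\label{strich}
There are $\eta>0$ and $C_0$ such that, if \textbf{(B)} holds, $0<\kappa\le1$ and $N_b(I)\le\eta\kappa$, then
\begin{equation}\label{str}
 \|U(t,s)f\|_{X_\kappa(I)}\le C_0\|f\|_2,\qquad s\in I .
\end{equation}
\end{thm}

We prove this by induction on $|I|$. Let $A\ge1$ and $\eta>0$ satisfy $A^2\eta^{1/q}\le1$, and let $T_*\ge1$. In the next three lemmas we assume that, for all $b$, $\kappa$, $I$ and $s\in I$,
\begin{equation}\label{IH}
 |I|\le T_*,\quad N_b(I)\le K_0\eta\kappa\quad\Longrightarrow\quad
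 \|U(t,s)f\|_{X_\kappa(I)}\le A\|f\|_2 .
\end{equation}
\emph{The implicit constants in these lemmas do not depend on $A$, $\eta$ or $T_*$.}

Given $T$ and $\kappa$, we denote by $\Ad^\gamma$, $\gamma\in\mathbb N_0^{2n}$, the iterated commutators with the $2n$ operators
\[
 \frac{y_1}{T\kappa},\ \dots,\ \frac{y_n}{T\kappa},\ \frac{D_1}{\kappa},\ \dots,\ \frac{D_n}{\kappa}.
\]
Their order is irrelevant, since $[y_i,D_j]$ is a scalar.

\begin{lem}\label{comm}
Let $0<\kappa\le1$, $\kappa^{-2}\le T\le T_*$ and $N_b([0,T])\le K_0\eta\kappa$. Assume that the Fourier transforms of the $b_j(t,\cdot)$ are supported in $\{|\xi|\le2\kappa\}$. Put $S(t)=e^{ita(D)}U(t,0)$. Then
\[
 \|\Ad^\gamma S(T)\|_{2\to2}\les_\gamma1\qquad\text{for all }\gamma .
\]
\end{lem}

\begin{proof}
We have $iS'=\widetilde BS$ with $\widetilde B(t)=e^{ita(D)}B(t)e^{-ita(D)}$. The operator $\widetilde B(t)$ is the sum of the terms
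\[
 Q\big[b_j(t),\ e^{it(a(\xi+\zeta)-a(\xi))}m_j(\xi)\big]
\]
and of their adjoints. A commutator with $D_l$ multiplies the symbol by $\zeta_l$, and a commutator with $y_l$ applies $i\partial_{\xi_l}$ to it. When $(T\kappa)^{-1}\partial_{\xi_l}$ falls on the exponential, it produces the factor
\[
 i\,\frac tT\,\frac\zeta\kappa\cdot\int_0^1\nabla\partial_la(\xi+\theta\zeta)\,d\theta .
\]
Note that $T\kappa\ge1$. Hence, for $\gamma\ne0$ and $0\le t\le T$, applying $\Ad^\gamma$ replaces $m_j$ by
\[
 (T\kappa)^{-1}\sigma_{j0}(\xi)+\sum_{1\le|\beta|\le|\gamma|}(\zeta/\kappa)^\beta\sigma_{j\beta}(t,\zeta,\xi).
\]
Here all the $\sigma_{j\beta}$ are supported in $\{|\xi|\le1\}$, and $\sum_j\|\sigma_{j\beta}(t)\|_{C^k}\les_{k,\gamma}1$. Accordingly we write
\[
 \Ad^\gamma\widetilde B(t)=e^{ita(D)}\big(R_\gamma(t)+Q_\gamma(t)\big)e^{-ita(D)},
\]
where $R_\gamma$ collects the terms with $\beta=0$. The factor $(\zeta/\kappa)^\beta$ turns $b_j$ into $\kappa^{-|\beta|}D^\beta b_j$. So $Q_\gamma$ is of type $\kappa$, by \eqref{LP2} and Lemma \ref{symbol}. Bernstein's and H\"older's inequalities give
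\begin{equation}\label{Rg}
 \int_0^T\|R_\gamma(t)\|_{2\to2}\,dt\les\frac{\kappa^{n/(d+2)}}{T\kappa}\int_0^T\|Z(t)\|_{d+2}\,dt
 \les(T\kappa^2)^{-1/(d+2)}\le1 .
\end{equation}

Each $\Ad^\gamma\widetilde B(t)$ is a bounded operator, continuous in $t$. Thus the conjugates of $\widetilde B$ by translations and modulations depend smoothly, in norm, on the parameters. The same is then true of $S$, and we may apply $\Ad^\gamma$ to the equation $iS'=\widetilde BS$. Put $h_\gamma(t)=S(t)^{-1}(\Ad^\gamma S(t))f$. Then $h_0=f$, while for $\gamma\ne0$ we have $h_\gamma(0)=0$ and
\[
 ih_\gamma'(t)=\sum_{0\ne\gamma'\le\gamma}\binom{\gamma}{\gamma'}
 U(0,t)\big(R_{\gamma'}(t)+Q_{\gamma'}(t)\big)U(t,0)\,h_{\gamma-\gamma'}(t).
\]
By \eqref{IH} and Lemma \ref{transfer}(i), $\|U(t,0)h(t)\|_{X_\kappa}\les A\|h\|_\V$. Using \eqref{duh} and \eqref{Rg}, we obtain
\[
 \|h_\gamma\|_\V\les_\gamma(1+A^2\eta^{1/q})\sum_{|\gamma'|<|\gamma|}\|h_{\gamma'}\|_\V .
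\]
The claim follows by induction on $|\gamma|$.
\end{proof}

\begin{lem}\label{kernel}
Under the hypotheses of Lemma \ref{comm}, $\|U(T,0)\|_{1\to\infty}\les\kappa^n$.
\end{lem}

\begin{proof}
Let $\widehat f=\chi(\xi/R)$ with $R\ge1$. It suffices to show that $\|U(T,0)f\|_\infty\les\kappa^n$ uniformly in $R$. Indeed, the hypotheses are invariant under translations in $y$, so this bounds $U(T,0)P_R$ from $L^1$ to $L^\infty$, and we can let $R\to\infty$.

Fix $y_0$. Since $a$ is uniformly convex, there is $\xi_0$ with $\nabla a(\xi_0)=y_0/T$. Consider the polynomial $\mu(\xi)=(1+|\xi-\xi_0|^2/\kappa^2)^n$, which satisfies $\kappa^{|\beta|}|\partial^\beta\mu|\les\mu$. For $Q=\Ad^\gamma S(T)$ we have the finite expansion
\[
 Q\mu(D)=\sum_\beta\frac{(-\kappa)^{|\beta|}}{\beta!}(\partial^\beta\mu)(D)\,\Ad^{(0,\beta)}Q .
\]
By Lemma \ref{comm}, $\|\mu(D)^{-1}Q\mu(D)\|_{2\to2}\les_\gamma1$. The derivatives of $\widehat f$ are bounded, so that $\|\mu(D)^{-1}y^\alpha f\|_2\les_\alpha\kappa^{n/2}$. Commuting $y^\alpha$ through $S(T)$, we get
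\[
 \|\mu(D)^{-1}y^\alpha S(T)f\|_2\les_\alpha(T\kappa)^{|\alpha|}\kappa^{n/2}.
\]
Let $\Lambda=T\kappa^2\ge1$ and $F(\theta)=\widehat{S(T)f}(\xi_0+\kappa\theta)$. By Lemma \ref{comm}, $F$ is a Schwartz function, and the last estimate reads
\begin{equation}\label{Fbound}
 \|\bra\theta^{-2n}\partial^\alpha F\|_2\les_\alpha\Lambda^{|\alpha|}.
\end{equation}
Now
\[
 |U(T,0)f(y_0)|=(2\pi)^{-n}\kappa^n\Big|\int e^{-i\Lambda\Phi(\theta)}F(\theta)\,d\theta\Big|,
\]
where $\Phi(\theta)=\kappa^{-2}\big(a(\xi_0+\kappa\theta)-a(\xi_0)-\kappa\theta\cdot\nabla a(\xi_0)\big)$. We have $|\nabla\Phi|\ge|\theta|$, and the higher derivatives of $\Phi$ are bounded. Thus $\nabla\Phi/|\nabla\Phi|^2$ and all its derivatives are $O(|\theta|^{-1})$ for $|\theta|\ge1$. We split $F=\chi F+(1-\chi)F$ and integrate by parts $3n$ times in the second term. The integral is then
\[
 \les\int_{|\theta|\le2}|F|\,d\theta+\Lambda^{-3n}\sum_{|\alpha|\le3n}\int\bra\theta^{-3n}|\partial^\alpha F|\,d\theta\les1,
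\]
by \eqref{Fbound} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimates for the propagator}

We next remove the restriction on the frequencies of $b$.

\begin{lem}\label{slab}
Let $\delta\le1$ be dyadic, $|I|\le T_*$, $s\in I$ and $N_b(I)\le\eta\delta$. If $0\le w\le1$ and $\int w\,dx\le\delta^{-n-2}$, then
\[
 \int_{I\times\R^n}w\,|U(t,s)f|^2\,dx\les\delta^{-2}\|f\|_2^2 .
\]
\end{lem}

\begin{proof}
We first prove the estimate for the propagator $U_\delta$ with coefficients $P_\delta b_j$. For $t,t'\in I$ with $|t-t'|\ge1$, we apply Lemma \ref{kernel} with $T=|t-t'|$ and $\kappa=\max\{\delta,T^{-1/2}\}$, as we may by \eqref{K0}. Taking adjoints when $t<t'$, we get
\begin{equation}\label{disp}
 \|U_\delta(t,t')\|_{1\to\infty}\les|t-t'|^{-n/2}+\delta^n .
\end{equation}
By the $TT^*$ argument, we have to show that the operator
\[
 g\mapsto\int_Iw(t)^{1/2}\,U_\delta(t,t')\,w(t')^{1/2}g(t')\,dt'
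\]
has norm $O(\delta^{-2})$ on $L^2(I\times\R^n)$.

The part $|t-t'|\le1$ has norm at most $2$, by unitarity. The part $|t-t'|\ge\delta^{-2}$ has Hilbert--Schmidt norm $\les\delta^n\int w\le\delta^{-2}$. In the remaining range, interpolation gives
\[
 \|U_\delta(t,t')\|_{p_0'\to p_0}\les|t-t'|^{-n/(n+2)},\qquad p_0=\frac{2(n+2)}{n}.
\]
By the Hardy--Littlewood--Sobolev inequality in $t$ and H\"older's inequality, this part has norm $\les\|w\|_{(n+2)/2}\le\delta^{-2}$. So the lemma holds for $U_\delta$.

Now let $v(t)=U(t,s)f$. For dyadic $\kappa\in(\delta,1]$, let $B^\kappa$ be defined like $B$, with coefficients $(P_\kappa-P_{\kappa/2})b_j$. It is of type $\kappa$, by \eqref{LP1} and Lemma \ref{symbol}. Since $P_1b_j=b_j$, Duhamel's formula gives $v(t)=U_\delta(t,s)h(t)$ with
\[
 h(t)=f-i\sum_{\delta<\kappa\le1}\int_s^tU_\delta(s,t')B^\kappa(t')v(t')\,dt' .
\]
For each such $\kappa$, hypothesis \eqref{IH} applies on $I$ to both $U$ and $U_\delta$. By \eqref{duh},
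\[
 \|h\|_\V\les\Big(1+A^2\sum_{\delta<\kappa\le1}(\eta\delta/\kappa)^{1/q}\Big)\|f\|_2\les\|f\|_2 .
\]
We conclude by Lemma \ref{transfer}(i), applied to $U_\delta$ in the weighted $L^2$ space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strich}]
Assume \eqref{IH}, and let $C_1$ be the constant in Lemma \ref{slab}. Let $|I|\le T_*$, $N_b(I)\le\eta\kappa$, $\|f\|_2=1$ and $v(t)=U(t,s)f$. For dyadic $\delta\le\kappa$ consider
\[
 \Omega_\delta=\{x\in I\times\R^n:\ (\A_\kappa v)^2>C_1\delta^n\}.
\]
Split $I$ into at most $2\kappa/\delta$ intervals $J$ with $N_b(J)\le\eta\delta$. We claim that $\Omega_\delta\cap(J\times\R^n)$ has measure less than $\delta^{-n-2}$. Otherwise it contains a set $E$ of exactly this measure, and $w=\phi_\kappa*1_E$ satisfies
\[
 \int_{J\times\R^n}w|v|^2=\int_E(\A_\kappa v)^2>C_1\delta^{-2},
\]
contradicting Lemma \ref{slab}. Therefore
\[
 |\Omega_\delta|\le2\kappa\,\delta^{-n-3}=2\kappa\,(\delta^{n/2})^{-p}.
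\]
Since also $\A_\kappa v\les\kappa^{n/2}$, this proves \eqref{str} for $|I|\le T_*$, with $C_0$ independent of $A$, $\eta$ and $T_*$.

By \eqref{triv}, after enlarging $C_0\ge1$, estimate \eqref{str} holds for all $b$ when $|I|\le1$. We now fix $A=2K_0C_0$ and $\eta=A^{-2q}$. Then \eqref{IH} holds with $T_*=1$. Suppose it holds for some $T_*$. An interval with $|I|\le2T_*$ and $N_b(I)\le K_0\eta\kappa$ splits into at most $2K_0$ intervals on which we have just proved \eqref{str}. By \eqref{disj}, hypothesis \eqref{IH} holds for $2T_*$. This completes the induction.
\end{proof}

We shall use the theorem in the following form. For integers $\nu\ge0$ define, both on $\R$ and on $\R^d$,
\[
 \omega_\nu(\cdot)=\min\{\bra{\cdot},2^\nu\}^d .
\]

\begin{prop}\label{oneway}
Assume \textbf{(B)} and $N_b(\R)\le\eta$. Let $v\in H^1(\R^d)$ have $y$--frequencies in the unit ball, and let
\[
 (D_t+a(D)+B(t))v=g_1+g_2,\qquad g_1,g_2\in L^2(\R^d).
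\]
Then, uniformly in $\nu\ge0$ and $\epsilon>0$,
\[
 \|\omega_\nu(t)v\|_{p,\infty}\les\|\omega_\nu(t)g_1\|_{p',1}+2^{\nu d}\mathcal E,
 \qquad \mathcal E=\epsilon^{1/2}\|v\|_2+\epsilon^{-1/2}\|g_2\|_2 .
\]
\end{prop}

\begin{proof}
The left side of the equation has $y$--frequencies in $\{|\xi|\le2\}$, so it equals $P_2g_1+P_2g_2$. We have $|v|=|P_1v|\les\A_1v$ and $|\bra{P_2g_1(t),\varphi}|\les\int|g_1|\A_1\varphi\,dy$.

On an interval $I$ of length $1/\epsilon$, choose $s$ with $\|v(s)\|_2\le\epsilon^{1/2}\|v\|_{L^2(I)}$. Duhamel's formula from time $s$, Theorem \ref{strich} with $\kappa=1$, and Lemma \ref{transfer} give
\[
 \|v\|_{L^{p,\infty}(I)}\les\|g_1\|_{L^{p',1}(I)}+\epsilon^{1/2}\|v\|_{L^2(I)}+\epsilon^{-1/2}\|g_2\|_{L^2(I)} .
\]
Here the last term bounds $\|g_2\|_{L^1(I;L^2)}$. Summing by \eqref{disj}, and using $p'<2<p$, we obtain for every half-line $J$
\begin{equation}\label{half}
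 \|v\|_{L^{p,\infty}(J)}\les\|g_1\|_{L^{p',1}(J)}+\mathcal E .
\end{equation}
For $0\le i\le\nu$ let $E_i=\{t:\ 2^{id}\le\omega_\nu(t)<2^{(i+1)d}\}$. The set $\bigcup_{j\ge i}E_j$ is a union of two half-lines, so \eqref{half} implies
\[
 \|\omega_\nu v\|_{L^{p,\infty}(E_i)}\les\sum_{j\ge i}2^{(i-j)d}\|\omega_\nu g_1\|_{L^{p',1}(E_j)}+2^{id}\mathcal E .
\]
We take the $\ell^p$ norm in $i$, and use Young's inequality and \eqref{disj}.
\end{proof}

\subsection{Estimate for small potentials}

From now on $\omega=\omega_\nu(x)$, and all bounds are uniform in $\nu$. Since $\omega(x+z)\les\bra z^d\omega(x)$, convolution with a measure $k$ on $\R^d$ is bounded for the norms $\|\omega\,\cdot\|_{p',1}$ and $\|\omega\,\cdot\|_{p,\infty}$, with norm
\[
 \les[k]:=\int\bra z^{d+1}\,d|k|(z).
\]
Moreover $\|c(\cdot-z)-c\|_{q,1}\le|z|\,\|\nabla c\|_{q,1}$. Together with \eqref{holder}, this gives
\begin{align}
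 \|\omega\,(k*(cu)-c\,(k*u))\|_{p',1}&\les[k]\,\|\nabla c\|_{q,1}\|\omega u\|_{p,\infty},\label{c1}\\
 \|k*c-c\|_{q,1}&\les[k]\,\|\nabla c\|_{q,1}\qquad\text{if }\textstyle\int dk=1.\label{c2}
\end{align}

\begin{prop}\label{small}
Let $r$ be as in \textbf{(V)}. There is $\rho_0=\rho_0(d,r)>0$ with the following property. Let $V_0,V_1$ be real, with $V_0$ Lipschitz and
\[
 \rho:=\|\nabla V_0\|_{q,1}+\|V_0\|_{d+2}+\|V_0\|_\infty+\|V_1\|_{q,1}+\|V_1\|_r\le\rho_0 .
\]
If $u\in H^2$ and $(-\Delta+V_0+V_1-1)u=f_1+f_2$, then for $0<\epsilon\le1$
\[
 \|\omega u\|_{p,\infty}\les\mathcal R:=\|\omega f_1\|_Y+2^{\nu d}\big(\epsilon^{1/2}\|u\|_2+\epsilon^{-1/2}\|f_2\|_2\big).
\]
\end{prop}

\begin{proof}
Since $\frac12-\frac1p=\frac{3}{2(d+2)}<\frac2d$, we have $H^2\subset L^p$, so the left side is finite. Take a finite smooth partition of unity in frequency. We require that one element $\psi_0$ vanish near the unit sphere, and that each of the others be supported in a ball of radius $1/8$ centered on the sphere. It is enough to prove, for each element $\psi$, that $v=\psi(D_t,D)u$ satisfies
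\begin{equation}\label{piece}
 \|\omega v\|_{p,\infty}\les\mathcal R+\rho\|\omega u\|_{p,\infty}.
\end{equation}

\emph{The elliptic part.} If $\psi=\psi_0$, then $v=G*(f_1+f_2-V_0u-V_1u)$, where $\widehat G=\psi_0/(\tau^2+|\xi|^2-1)$ is a symbol of order $-2$. Hence $\bra x^dG\in L^s$ whenever $0\le1-1/s<2/d$. By Young's inequality, $\|\omega\,G*f\|_p\les\|\omega f\|_2$, and for $2\le\tilde p\le\infty$
\[
 \|\omega\,G*(V_0u+V_1u)\|_{\tilde p}\les(\|V_0\|_\infty+\|V_1\|_r)\|\omega u\|_{\tilde p}.
\]
By interpolation the same bound holds in $L^{p,\infty}$, and \eqref{piece} follows.

\emph{The parts near the sphere.} Let $\psi$ be supported within $1/8$ of a unit vector $\theta_0$. Let $\theta$ be any unit vector with $|\theta-\theta_0|\le1/8$, and choose orthogonal coordinates with $t=x\cdot\theta$. Then $|\tau-1|\le1/4$ and $|\xi|\le1/4$ on the support of $\psi$. For $|\xi|\le1/2$ and complex $|z|\le1/2$ we expand
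\[
 -\sqrt{1-|\xi|^2-z}=\sum_{j\ge0}a_j(\xi)z^j,\qquad
 \frac{\psi(\tau,\xi)}{\tau+\sqrt{1-|\xi|^2-z}}=\sum_{j\ge0}e_j(\tau,\xi)z^j .
\]
By Cauchy's estimates, the $C^k$ norms of $a_j$ and $e_j$ are $O_k(2^j)$. In particular the kernel $k_j$ of $E_j=e_j(D_t,D)$ has $[k_j]\les2^j$. Comparing coefficients in
\[
 \Big(\tau+\sum_ja_jz^j\Big)\psi=\Big(\sum_je_jz^j\Big)(\tau^2+|\xi|^2-1+z),
\]
we find
\[
 (D_t+a_0(D))v=E_0(-\Delta-1)u,\qquad a_j(D)v=E_j(-\Delta-1)u+E_{j-1}u\quad(j\ge1).
\]
We may assume $\|V_0\|_\infty\le1/8$. Multiplying by $V_0^j$ and summing, we get
\begin{equation}\label{division}
 D_tv+\sum_{j\ge0}V_0^ja_j(D)v=\sum_{j\ge0}V_0^j\big(E_j(f_1+f_2-V_1u)-[E_j,V_0]u\big).
\end{equation}

We now put the left side in the form \eqref{evol}. Let $a(\xi)=F(|\xi|^2)$, where $F$ is smooth and convex on $[0,\infty)$, equal to $-\sqrt{1-s}$ for $s\le1/4$, and affine for large $s$. For $j\ge1$ let
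\[
 m_j=\tfrac12\,4^{-j}\chi(4\xi)\,a_j(\xi),\qquad c_j=(4V_0)^j,\qquad b_j=P_{1/2}c_j .
\]
We have $|c_j|\le4|V_0|$ and $|\nabla c_j|\le4|\nabla V_0|$. Thus \textbf{(B)} holds, and $N_b(\R)\les\rho^q$ is less than $\eta$ if $\rho_0$ is small. Also $a_0(D)v=a(D)v$ and $V_0^ja_j(D)v=2c_jm_j(D)v$. So \eqref{division} becomes $(D_t+a(D)+B(t))v=g_1+g_2$, with $g_2=\sum_{j\ge0}V_0^jE_jf_2$ and
\[
\begin{aligned}
 g_1={}&\sum_{j\ge0}V_0^j\big(E_j(f_1-V_1u)-[E_j,V_0]u\big)\\
 &+\sum_{j\ge1}\big(2(b_j-c_j)m_j(D)v+[m_j(D),b_j]v\big).
\end{aligned}
\]
The operators $m_j(D)$ and $P_{1/2}$ are convolutions with measures on $\R^d$, for which $[k]\les2^{-j}$ and $[k]\les1$ respectively. From \eqref{holder}, \eqref{c1} and \eqref{c2} we obtain
\[
 \|\omega g_1\|_{p',1}\les\|\omega f_1\|_{p',1}+\rho\|\omega u\|_{p,\infty},\qquad \|g_2\|_2\les\|f_2\|_2 .
\]
Since $\omega_\nu(x\cdot\theta)\le\omega(x)$, Proposition \ref{oneway} bounds $\|\omega_\nu(x\cdot\theta)v\|_{p,\infty}$ by the right side of \eqref{piece}. We use this for $d$ linearly independent choices $\theta_1,\dots,\theta_d$ of $\theta$. As $\omega(x)\les\sum_i\omega_\nu(x\cdot\theta_i)$, estimate \eqref{piece} follows.
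\end{proof}

\subsection{Proof of Theorems \ref{main}, \ref{high} and \ref{sharp}}

Fix a real $\varphi\in C_c^\infty(\R^d)$ with integral one, and let $\varphi_L=L^{-d}\varphi(\cdot/L)$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma\subset(0,\infty)$ be compact. Since $q\le\max\{2,d/2\}<q^*$, we may assume $q\le r\le q^*$. Put $V_0=\varphi_L*\lr$. As $L\to\infty$, convolution with $\varphi_L$ tends strongly to zero on $L^{q,1}$ and on $L^{q^*}$, because $q>1$ and $C_c^\infty$ is dense in both spaces. Also $\|V_0\|_\infty\to0$. Hence
\[
 \|\nabla V_0\|_{q,1}+\|V_0\|_{d+2}+\|V_0\|_\infty\to0 .
\]
For fixed $L$, we have $V-V_0\in L^{q,1}\cap L^r$ by \eqref{c2}. We can therefore write $V-V_0=V_1+V_2$, where $V_1$ is arbitrarily small in this space, and $V_2$ is bounded and supported in a ball $\{|x|\le R\}$.

For $\lambda\in\Sigma$, dilation by $\sqrt\lambda$ changes all our norms and weights by bounded factors. So we can choose $L$ and $V_1$ such that Proposition \ref{small} applies, after rescaling, at every $\lambda\in\Sigma$. We move $V_2u$ to the right side of the equation. If $u\in H^2$ and $(H-\lambda)u=f_1+f_2$, we obtain
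\begin{equation}\label{apriori}
 \|\omega_\nu u\|_{p,\infty}\le C\|u\|_{L^2(|x|\le R)}
 +C2^{\nu d}\big(\|f_1\|_Y+\epsilon^{1/2}\|u\|_2+\epsilon^{-1/2}\|f_2\|_2\big),
\end{equation}
with $C$ independent of $\lambda\in\Sigma$, $\nu\ge0$ and $\epsilon\in(0,1]$. We also note that $\bra x^{2-2d}\in L^{q,1}$, so that by \eqref{holder}
\begin{equation}\label{toL2}
 \|\bra xu\|_2\les\|\bra x^du\|_{p,\infty}.
\end{equation}

(i) Let $u$ be a normalized eigenfunction with eigenvalue in $\Sigma$. In \eqref{apriori} we take $f_1=f_2=0$, and let first $\epsilon\to0$ and then $\nu\to\infty$. By \eqref{toL2}, $\|\bra xu\|_2\le C$. The equation gives $\|u\|_{H^2}\le C$. Thus all these eigenfunctions lie in a compact subset of $L^2$, which contains no infinite orthonormal system.

(ii) Suppose that \eqref{LAP} fails. Then there are $\lambda_k\to\lambda$ in $\Sigma$, $0<|\epsilon_k|\le1$ and $u_k\in H^2$ such that
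\[
 \|u_k\|_{p,\infty}=1,\qquad g_k=(H-\lambda_k-i\epsilon_k)u_k,\qquad \|g_k\|_Y\to0 .
\]
We have $|\epsilon_k|\,\|u_k\|_2^2=|\operatorname{Im}\bra{g_k,u_k}|\to0$. Apply \eqref{apriori} with $f_1=g_k$, $f_2=i\epsilon_ku_k$ and $\epsilon=|\epsilon_k|$. For each fixed $\nu$ this gives
\begin{equation}\label{seq}
 \|\omega_\nu u_k\|_{p,\infty}\le C\|u_k\|_{L^2(|x|\le R)}+o(1).
\end{equation}
The sequence $u_k$ is bounded in $L^2_{\rm loc}$, and $(H-\lambda_k)u_k\to0$ in $L^2$. Since $V$ is infinitesimally form bounded, Caccioppoli's inequality shows that $u_k$ is bounded in $H^1_{\rm loc}$. So a subsequence converges, in $L^2_{\rm loc}$ and almost everywhere, to a function $u$.

By \eqref{seq} with $\nu=0$, we have $u\ne0$. By \eqref{seq} and Fatou's lemma, $\|\omega_\nu u\|_{p,\infty}$ is bounded uniformly in $\nu$, so $u\in L^2$ by \eqref{toL2}. Finally $\bra{u,(H-\lambda)f}=0$ for all $f$ in the core $C_c^\infty$. Hence $\lambda\in\Sigma$ is an eigenvalue, a contradiction.

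(iii) Let $f\in C_c^\infty$ and let $\Sigma$ be an interval as in (ii). By \eqref{LAP} and \eqref{holder}, $\bra{(H-\lambda-i\epsilon)^{-1}f,f}$ is bounded for $\lambda\in\Sigma$ and $0<\epsilon\le1$. By Stone's formula, the spectral measure of $f$ has bounded density in the interior of $\Sigma$. The negative spectrum is discrete. Together with (i), this shows that the singular part of every spectral measure is carried by a countable set, so $\sigma_{\rm sc}(H)=\emptyset$. The identity $\sigma_{\rm ac}(H)=[0,\infty)$ then follows from (i) and $\sigma_{\rm ess}(H)=[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
If $\lambda>0$ is an eigenvalue, then $-\Delta+\widetilde V$ has eigenvalue $1$, where $\widetilde V(x)=\lambda^{-1}V(x/\sqrt\lambda)$. By scaling and the Sobolev inequality,
\[
 \|\widetilde V\|_{q^*}\les\|\nabla\widetilde V\|_{q,1}=\lambda^{-1/q}\|\nabla V\|_{q,1}.
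\]
Take $V_0=\varphi*\widetilde V$, $V_1=\widetilde V-V_0$ and $r=q^*$. By Young's inequality and \eqref{c2}, $\rho\les\lambda^{-1/q}\|\nabla V\|_{q,1}$. If $\rho\le\rho_0$, then Proposition \ref{small} with $f_1=f_2=0$, $\nu=0$ and $\epsilon\to0$ shows that the eigenfunction vanishes. Hence $\rho>\rho_0$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) We follow \cite[Theorem 2.1]{FS}, with $|y|^6$ in place of $|y|^4$. Let
\[
 g(t)=2t-\sin2t,\qquad \Theta=M^2+g(t)^2+|y|^6,\qquad u=\Theta^{-d}\sin t .
\]
Then $\Theta^{1/2}\simeq M+|t|+|y|^3$ and $u\in L^1\cap H^2$. Since $g'=4\sin^2t$, we have $(-\Delta+V_M)u=u$ with
\[
 V_M=-8d\,\frac{g(t)\sin2t}{\Theta}+d(d+1)\frac{|\nabla\Theta|^2}{\Theta^2}-d\,\frac{\Delta\Theta}{\Theta}.
\]
The first term and its gradient are $O(\Theta^{-1/2})$. For the other two we use $|\partial^\beta\Theta|\les\Theta^{1-|\beta|/6}$, which holds for $|\beta|\le3$. Uniformly in $M\ge1$, we find
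\begin{equation}\label{example}
 |V_M|\les(M+|t|+|y|^3)^{-2/3},\qquad |\nabla V_M|\les(M+|t|+|y|^3)^{-1}.
\end{equation}
For $s>q$ we have $\int(M+|t|+|y|^3)^{-s}dx=C_sM^{q-s}$ with $C_s<\infty$. As $2q^*/3>q$, this proves (i).

(ii) Let $(\lambda_j)_{j\ge1}$ list the positive rationals, each infinitely often. By (i) and scaling, there are potentials $V^{(j)}$ with eigenvalue $\lambda_j$ and
\[
 \|V^{(j)}\|_{q^*}+\|V^{(j)}\|_\infty+\|\nabla V^{(j)}\|_{q+1/j}+\|\nabla V^{(j)}\|_\infty\le2^{-j}.
\]
Each $V^{(j)}$ tends to zero at infinity and has gradient in $L^s$ for all $s>q$. Let $u_j\in L^1\cap H^2$ be the eigenfunction, normalized by $\|u_j\|_{p,\infty}=1$. We translate the pairs $(V^{(j)},u_j)$ one after another so that $\|V^{(i)}u_j\|_Y\le2^{-i-j}$ whenever $i\ne j$.

Then $V=\sum_jV^{(j)}$ has the required integrability, and $\|(H-\lambda_j)u_j\|_Y\le2^{-j}$. Suppose \eqref{LAP} held on $\Sigma$. For the infinitely many $j$ with $\lambda_j\in\Sigma$, we could apply it to $f=(H-\lambda_j-i\epsilon)u_j$ and let $\epsilon\to0$. This would give $1\le C2^{-j}$, which is absurd.
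\end{proof}

\section{Applications}\label{appl}

We describe three classes of potentials covered by Theorem \ref{main}.

\subsection{Coulomb potentials of finite charge distributions}

Let $d=3$, so that $q=5/3$, $q^*=15/4$ and $p=5$. Let $\mu$ be any finite signed measure on $\R^3$, and
\[
 V(x)=\int\frac{d\mu(z)}{|x-z|}.
\]
With a smooth cutoff we write $|x|^{-1}=k_0+k_1$, where $k_0$ has compact support and $k_1$ is smooth. Then $k_0\in L^{5/3,1}\cap L^2$, $k_1\in L^{15/4}$, and $|\nabla k_1|\les\bra x^{-2}\in L^{5/3,1}$. By Minkowski's inequality, \textbf{(V)} holds with $\sr=k_0*\mu$ and $\lr=k_1*\mu$. In particular the operator
\[
 -\Delta+\sum_{j=1}^\infty\frac{Z_j}{|x-x_j|},\qquad \sum_j|Z_j|<\infty,
\]
has no singular continuous spectrum, whatever the positions $x_j$ and the signs of the charges $Z_j$.

\subsection{Potentials with anisotropic decay}

Let $V$ be real, tend to zero at infinity, and satisfy
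\[
 |\nabla V(x)|\les\big(1+|x_1|^{\alpha_1}+\dots+|x_d|^{\alpha_d}\big)^{-1},\qquad
 \alpha_i>0,\quad \sum_{i=1}^d\frac1{\alpha_i}<\frac{d+2}3 .
\]
Then $\nabla V\in L^s\cap L^\infty$ for some $s<q$, so Theorems \ref{main} and \ref{high} apply. The potentials \eqref{example} have $\alpha=(1,3,\dots,3)$ and lie on the boundary of this range.

\subsection{Families of waveguides}\label{guides}

Let $Q\in C_c^\infty(\R^n)$ be real and such that $-\Delta_y+Q$ has an eigenvalue $-E<0$, with eigenfunction $\Psi$. Let $\chi_0\in C_c^\infty(\R)$ be real and equal to one on $[-1,1]$. For large $j$ put
\[
 V^{(j)}=\ell_j^{-2}\,Q(y/\ell_j)\,\chi_0(t/L_j),\qquad \ell_j=2^j,\quad L_j=j^{-2q}\ell_j^3 .
\]
Move each $V^{(j)}$ by an arbitrary rigid motion, and let $V$ be their sum. Since $\|\nabla V^{(j)}\|_{q,1}\les(L_j\ell_j^{-3})^{1/q}=j^{-2}$, Assumption \textbf{(V)} holds. If the guides are placed far enough apart, then $|x||\nabla V|$ is unbounded and
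\[
 \int|V|^{(d+1)/2}\,dx\simeq\sum_jL_j\ell_j^{-2}=\infty .
\]

This example also shows that $p$ is optimal. Fix $\lambda>0$ and a nonzero $\chi_1\in C_c^\infty(-1,1)$. In the coordinates of the $j$-th guide let
\[
 u_j=e^{ik_jt}\,\chi_1(t/L_j)\,\Psi(y/\ell_j),\qquad k_j^2=\lambda+E\ell_j^{-2}.
\]
In $(-\Delta+V^{(j)}-\lambda)u_j$ only the terms containing derivatives of $\chi_1$ survive, and they carry a factor $O(L_j^{-1})$. The other guides contribute as little as we wish if they are far enough apart. Hence, for $2\le s<p$,
\[
 \frac{\|u_j\|_{s,\infty}}{\|(H-\lambda)u_j\|_{s',1}+\|(H-\lambda)u_j\|_2}
 \gtrsim L_j\,(L_j\ell_j^n)^{\frac2s-1}\to\infty .
\]
So \eqref{LAP} fails for this potential, at every positive energy, if $p$ is replaced by any such $s$.

\begin{thebibliography}{99}

\bibitem{BDN} T. A. Bui, P. D'Ancona and F. Nicola, \emph{Sharp $L^p$ estimates for Schr\"odinger groups on spaces of homogeneous type}, Rev. Mat. Iberoam. 36 (2020), 455--484.

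\bibitem{DN} P. D'Ancona and F. Nicola, \emph{Sharp $L^p$ estimates for Schr\"odinger groups}, Rev. Mat. Iberoam. 32 (2016), 1019--1038.

\bibitem{FS} R. L. Frank and B. Simon, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. II}, J. Spectr. Theory 7 (2017), 633--658.

\bibitem{GS} M. Goldberg and W. Schlag, \emph{A limiting absorption principle for the three-dimensional Schr\"odinger equation with $L^p$ potentials}, Int. Math. Res. Not. 2004, no. 75, 4049--4071.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{IkS} T. Ikebe and Y. Sait\=o, \emph{Limiting absorption method and absolute continuity for the Schr\"odinger operator}, J. Math. Kyoto Univ. 12 (1972), 513--542.

\bibitem{IJ} A. D. Ionescu and D. Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. 13 (2003), 1029--1081.

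\bibitem{IS} A. D. Ionescu and W. Schlag, \emph{Agmon--Kato--Kuroda theorems for a large class of perturbations}, Duke Math. J. 131 (2006), 397--440.

\bibitem{JM} T. Jecko and A. Mbarek, \emph{Limiting absorption principle for Schr\"odinger operators with oscillating potential}, arXiv:1610.04369.

\bibitem{JN} A. Jensen and S. Nakamura, \emph{$L^p$-mapping properties of functions of Schr\"odinger operators and their applications to scattering theory}, J. Math. Soc. Japan 47 (1995), 253--273.

\bibitem{KRS} C. E. Kenig, A. Ruiz and C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.

\bibitem{KST} H. Koch, H. F. Smith and D. Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, Amer. J. Math. 136 (2014), 1629--1663.

\bibitem{KT1} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005), 217--284.

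\bibitem{KT2} H. Koch and D. Tataru, \emph{Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. 267 (2006), 419--449.

\bibitem{La} M. D. Larsen, \emph{Limiting absorption principle and radiation conditions for Schr\"odinger operators with long-range potentials}, arXiv:2209.03291.

\bibitem{L} R. Lavine, \emph{Absolute continuity of positive spectrum for Schr\"odinger operators with long-range potentials}, J. Funct. Anal. 12 (1973), 30--54.

\bibitem{Ma} A. Martin, \emph{On the limiting absorption principle for a new class of Schr\"odinger Hamiltonians}, arXiv:1510.03543.

\bibitem{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981), 391--408.

\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. 1 (1994), 729--737.

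\bibitem{W} J. Weidmann, \emph{Zur Spektraltheorie von Sturm-Liouville-Operatoren}, Math. Z. 98 (1967), 268--302.

\end{thebibliography}

\end{document}
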